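\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathfrak C}
\newcommand{\Op}{\mathbb O}
\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title[Crossed products and non-simple purely infinite algebras]{Crossed products by completely positive maps and the classification of non-simple purely infinite $C^*$-algebras}
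\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Completely positive map, crossed product, purely infinite $C^*$-algebra, ideal-related $K$-theory, cosheaf, range of the invariant}
\subjclass[2020]{46L35, 46L55, 46L80, 19K35}

\begin{document}

\begin{abstract}
We determine all separable, nuclear, stable, $\OO_\infty$-stable $C^*$-algebras whose ideals satisfy the UCT, with no restriction on the ideal lattice. They are classified by the primitive ideal space together with the cosheaf of $K$-theory spectra of ideals. Our main result gives the range of this invariant: every cosheaf of $KU$-modules with countable homotopy groups, on every second countable locally compact sober space, occurs.

The algebra with a given invariant is constructed as a crossed product of a type I $C^*$-algebra by a completely positive map. Hence every algebra in the class is such a crossed product.

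On the way we prove a universal coefficient theorem for ideal-related $E$-theory over an arbitrary second countable sober space.
\end{abstract}

\maketitle

\section{Introduction}

Crossed products by endomorphisms, Exel's crossed products \cite{exel} and graph $C^*$-algebras can all be treated within one construction, developed by Kwa\'sniewski \cite{kwa}: the crossed product $C^*(A,\varrho)$ of a $C^*$-algebra $A$ by a completely positive map $\varrho$. A principal use of such constructions is to supply purely infinite $C^*$-algebras with prescribed invariants. In the simple case the picture is complete. By the Kirchberg--Phillips theorem \cite{phillips}, a stable Kirchberg algebra satisfying the universal coefficient theorem (UCT) is determined by its $K$-groups. Every pair of countable abelian groups occurs, and there are models among crossed products by endomorphisms and Cuntz--Pimsner algebras \cite{rordam1}, \cite{kumjian}, \cite{katsura4}.

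For non-simple algebras, Kirchberg \cite{kirchberg}, see \cite{gabe-class}, reduced isomorphism to equivalence in ideal-related $KK$-theory. His theorem does not say which algebras exist, or how to obtain such an equivalence from $K$-theory. These problems have been studied for one class of primitive ideal spaces at a time. There are answers for algebras with one non-trivial ideal \cite{rordam2}, for certain finite spaces \cite{mn2}, \cite{bm}, for totally disconnected compact metrizable spaces \cite{dm}, and for the interval under restrictions on the fibres \cite{de}. It is also known that the obvious invariants fail. Meyer and Nest \cite{mn2} found a space with four points over which the $K$-groups of all subquotients, with the natural maps between them, do not determine the algebra. Dadarlat \cite{dadarlat} found continuous fields with all fibres $\OO_2$ and non-zero $K$-theory. So we are left with the question:
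\begin{center}
Which non-simple purely infinite algebras are there,\\ and do crossed products produce all of them?
\end{center}

Let $\CC$ be the class of separable, nuclear, stable $C^*$-algebras $B\cong B\otimes\OO_\infty$ all of whose ideals satisfy the UCT. The space $X=\Prim B$ is a \emph{Dini space}: it is second countable, locally compact and sober. To an open set $U\subseteq X$ we attach the $K$-theory spectrum $K_B(U)$ of the corresponding ideal, as a module over the complex $K$-theory spectrum $KU$. The functor $K_B$ satisfies the Mayer--Vietoris condition, is continuous under directed unions, and has countable homotopy groups. We call any functor with these three properties a \emph{countable cosheaf} on $X$. Our answer for the class $\CC$ (Theorem \ref{main}) has three parts:
\begin{itemize}
\item[(1)] for every Dini space $X$ and every countable cosheaf $F$ on $X$ there is $B\in\CC$ with $\Prim B\cong X$ and $K_B\simeq F$;
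\item[(2)] the pair $(\Prim B,K_B)$ determines $B\in \CC$, and every equivalence of such pairs comes from an isomorphism;
\item[(3)] every $B\in\CC$ is isomorphic to $C^*(A,\varrho)$ for a type I $C^*$-algebra $A$ and a completely positive map $\varrho:A\to A$.
\end{itemize}
When $X$ is a point, (1) and (2) are the classification of stable UCT Kirchberg algebras recalled above. After tensoring with the universal UHF algebra the invariant becomes purely algebraic, for every $X$ (Remark \ref{rational}).

The main difficulty lies in (1). An abstract cosheaf gives no $C^*$-algebra to start from, and the usual building blocks are missing because points of $X$ need not have smallest neighbourhoods. We show that every class in $\pi_0F(U)$ is carried by a continuous map from a closed subset of the Hilbert cube into $U$ (Proposition \ref{cycle}). We then enlarge such maps to open maps without changing $K$-theory. The resulting type I algebras generate all countable cosheaves (Theorem \ref{realization}), and a crossed product removes their superfluous ideals (Theorem \ref{crossed}).

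Let us describe the closest earlier work. Part (2) rests on Kirchberg's theorem, on the $E$-theory of Dadarlat and Meyer \cite{dm}, and on Gabe's comparison of $E$-theory with $KK$-theory \cite{gabe-lift}. What we add is Theorem \ref{uct}. For finite spaces, both that theorem and (1) are essentially reformulations of results of Meyer and Nest \cite{mn1}. The idea of describing ideal-related $E$-theory by sheaves or cosheaves is not ours; as we understand it, Bunke \cite{bunke2} carries it out for locally compact Hausdorff spaces and for spaces covered by finite open subspaces. The use of a Pimsner algebra to cut down the ideal lattice while keeping $K$-theory goes back to Kumjian \cite{kumjian} and to Harnisch and Kirchberg \cite{hk}, and Section \ref{sec-crossed} adapts their method.

The case $F=0$ of (1) says that every Dini space is the primitive ideal space of a separable nuclear $C^*$-algebra. This is asked in \cite[Problem LXXI]{stw}. It was reduced to a topological statement in \cite{hk}, and announced for coherent spaces by Ioffe and Kirchberg \cite{kirchberg2}. We need that topological statement as an ingredient, so we prove it (Proposition \ref{open}). By itself it gives no control of $K$-theory, which is our subject.

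The paper is arranged as follows. Section \ref{sec-prelim} states the results that we quote. Section \ref{sec-uct} contains the universal coefficient theorem. In Section \ref{sec-open} we construct open maps onto Dini spaces, and in Section \ref{sec-real} we use them to realize cosheaves by type I algebras. In Section \ref{sec-crossed} we pass to crossed products and prove (1)--(3).

\subsection{Conventions and notation}
Ideals are closed and two-sided. All $C^*$-algebras, except multiplier algebras and algebras of bounded functions, are separable. We write $\K$ for the compact operators and $SA=C_0(\R)\otimes A$. Compact spaces need not be Hausdorff. The lattice of open subsets of $X$ is denoted by $\Op(X)$.

\section{Preliminaries}\label{sec-prelim}

We collect here the facts about spaces, $E$-theory, cosheaves and Toeplitz algebras that will be used.

\subsection{Dini spaces}
A filter in $\Op(X)$ is \emph{completely prime} if, whenever it contains the union of a family of open sets, it contains a member of that family. A $T_0$-space is \emph{sober} if each such filter is the neighbourhood filter of a point. A sober space is determined by its lattice of open sets. A \emph{Dini space} is a second countable sober space in which every point has a base of compact neighbourhoods. The primitive ideal space of a separable $C^*$-algebra is a Dini space, see \cite{hk}.

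For open sets we write $V\ll U$ if $V\subseteq Q\subseteq U$ for a compact set $Q$. In a Dini space the sets $V\ll U$ form a directed family with union $U$. Hence a compact subset of $U_1\cup\dots\cup U_r$ is covered by some open sets $V_i\ll U_i$. In particular, $V\ll U$ implies $V\ll V'\ll U$ for some $V'$. A \emph{base lattice} is a countable base that contains $\emptyset$ and $X$ and is closed under finite unions and intersections.

\subsection{$C^*$-algebras over a space and $E$-theory}
Let $X$ be second countable and sober. A \emph{$C^*$-algebra over $X$} is a $C^*$-algebra $A$ with a continuous map $\psi_A:\Prim A\to X$, see \cite{mn1}. We denote by $A(U)$ the ideal corresponding to $\psi_A^{-1}(U)$. A linear map $A\to B$ is \emph{equivariant} if it sends each $A(U)$ into $B(U)$. An \emph{extension over $X$} is a short exact sequence that remains exact on every $U$.

We call $A$ \emph{open} if $\psi_A$ is an open map. Open algebras are closed under countable direct sums and under tensoring with $C_0(\R)$ or $\K$. They are also closed under extensions over $X$, because the image of an open set is the union of the images of its parts in the ideal and in the quotient.

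We use the following properties of the category $E(X)$ of Dadarlat and Meyer \cite[Section 2 and Theorem 3.10]{dm}.
\begin{itemize}
\item[(E1)] Morphisms $A\to B$ are homotopy classes of asymptotic morphisms $\varphi_t:SA\otimes\K\to SB\otimes\K$ such that, for every $U$ and $a\in (SA\otimes \K)(U)$, the distance from $\varphi_t(a)$ to $(SB\otimes\K)(U)$ tends to zero.
\item[(E2)] The canonical functor to $E(X)$ is the universal homotopy invariant, stable, half-exact functor on $C^*$-algebras over $X$. The category $E(X)$ is triangulated, its exact triangles come from extensions over $X$, and countable direct sums are coproducts.
\item[(E3)] A morphism $A\to B$ is invertible if and only if the induced element of $E_0(A(U),B(U))$ is invertible for every open $U$.
\end{itemize}
The \emph{bootstrap class} consists of the algebras that are $E$-equivalent to commutative ones. It contains all type I algebras and is closed under cones and countable sums. An $E$-theory class between two of its members is invertible as soon as it is bijective on $K$-theory. A nuclear algebra belongs to it exactly when it satisfies the UCT.

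The next statement combines Kirchberg's theorem \cite{kirchberg}, \cite{gabe-class} with the identification of ideal-related $E$-theory and $KK$-theory for such algebras in \cite{gabe-lift}.

\begin{thm}[Kirchberg, Gabe]\label{kg}
Let $B_1,B_2$ be nuclear, stable, $\OO_\infty$-stable $C^*$-algebras over $X$ such that $\psi_{B_1}$ and $\psi_{B_2}$ are homeomorphisms. Every invertible element of $E_0(X;B_1,B_2)$ is the class of an equivariant isomorphism.
\end{thm}

We also need two standard lemmas, cf. \cite{dm} and \cite{neeman}.

\begin{lem}\label{cones}
Up to suspension and isomorphism in $E(X)$, the cone of a morphism $A\to B$ is an extension over $X$ of $SA\otimes\K$ by $S^2B\otimes\K$.
\end{lem}
\begin{proof}
Put $A'=SA\otimes\K$ and $B'=SB\otimes\K$, and represent the morphism by $(\varphi_t)_{t\geq0}$. Let
$$
D=\{(a,b)\in A'\oplus C_b([0,\infty),B'):\ \|\varphi_t(a)-b(t)\|\to0\},
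$$
and let $D(U)$ consist of the pairs with $a\in A'(U)$ and $b(t)\in B'(U)$ for all $t$. By (E1), $D$ is an extension over $X$ of $A'$ by the contractible algebra $C_0([0,\infty),B')$. So $D\to A'$ is invertible in $E(X)$. Its composition with $\varphi$ is homotopic to $(a,b)\mapsto b(0)$, through the maps $(a,b)\mapsto b(st)$, $0\leq s\leq1$. The kernel of the surjection $(a,b)\mapsto b(0)$ is the required extension.
\end{proof}

A class of objects in a triangulated category with countable coproducts is \emph{localizing} if it is closed under isomorphisms, shifts, cones and countable coproducts.

\begin{lem}\label{cellular}
Let $\RR$ be a localizing class, and let $H$ be a graded homological functor preserving countable coproducts. Suppose that every object receives a morphism from an object of $\RR$ which is surjective on $H$. Then every object receives one which is bijective on $H$.
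\end{lem}
\begin{proof}
Fix an object $T$ and a morphism $R_0\to T$ as in the assumption. Given $R_n\to T$ with fibre $N$, choose $R\to N$ surjective on $H$, with $R\in\RR$. Let $R_{n+1}$ be the cone of $R\to R_n$. The morphism to $T$ extends to $R_{n+1}$, and the kernel of $H(R_n)\to H(T)$ vanishes in $H(R_{n+1})$. The homotopy colimit of the $R_n$ lies in $\RR$ and maps to $T$, and its homology is $\colim H(R_n)=H(T)$.
\end{proof}

\subsection{Cosheaves}
There is a functor $K$ from $C^*$-algebras to the stable $\infty$-category of $KU$-modules with $K(\C)=KU$ and $\pi_*K(A)=K_*(A)$, see \cite{ln}, \cite{bunke1}. It is homotopy invariant and stable. It takes extensions to fibre sequences and inductive limits to colimits.

For a poset $\Lambda$, let $\DD(\Lambda)$ be the homotopy category of functors from $\Lambda$ to $KU$-modules. It is triangulated, and cones and coproducts are formed objectwise. We write $\map(F,F')$ for mapping spectra and $[F,F']_*$ for their homotopy groups. For $W\in\Lambda$ put $\C_W(U)=\C$ if $W\leq U$ and $\C_W(U)=0$ otherwise. Let $h_W=K(\C_W(-))$. By the Yoneda lemma,
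\begin{equation}\label{yoneda}
\map(h_W,F)\simeq F(W),
\end{equation}
naturally in $W$ and $F$.

\begin{dfn}
A \emph{cosheaf} on $X$ is a functor $F$ from $\Op(X)$ to $KU$-modules such that
\begin{itemize}
\item[i)] $F(\emptyset)=0$, and $F(U\cup V)$ is the pushout of $F(U)\leftarrow F(U\cap V)\to F(V)$;
\item[ii)] $F(\bigcup_iU_i)=\colim_iF(U_i)$ for every directed family $(U_i)$.
\end{itemize}
It is \emph{countable} if all groups $\pi_nF(U)$ are countable.
\end{dfn}

Countable cosheaves form a localizing class in $\DD(\Op(X))$. By ii), a cosheaf $F$ is the left Kan extension of its restriction to any base lattice $\Lambda$. Hence a morphism of cosheaves is an equivalence if it is one on $\Lambda$, and
\begin{equation}\label{restriction}
[F,F']_*\cong[F|_\Lambda,F'|_\Lambda]_*.
\end{equation}

For $A$ over $X$ we put $K_A(U)=K(A(U))$. This is a countable cosheaf, since $A(U\cup V)/A(U)\cong A(V)/A(U\cap V)$ and $K$-theory is continuous. By (E2), $A\mapsto K_A$ induces an exact functor $E(X)\to\DD(\Op(X))$ that preserves countable coproducts.

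\subsection{Crossed products and Toeplitz algebras}\label{toeplitz}
Let $\varrho:A\to A$ be completely positive. Its GNS correspondence $M_\varrho$ is the Hausdorff completion of $A\odot A$ for the inner product $\langle a\otimes b,c\otimes d\rangle=b^*\varrho(a^*c)d$. By \cite[Theorem 3.13]{kwa}, $C^*(A,\varrho)$ is the Cuntz--Pimsner algebra of $M_\varrho$. If no non-zero element of $A$ acts compactly on $M_\varrho$, it is therefore the Toeplitz algebra $\TT(M_\varrho)$.

For a correspondence $M$ over $A$, the algebra $\TT(M)$ is generated by $A$ and the range of a universal representation $t:M\to\TT(M)$. It is densely spanned by $A$ and the monomials
\begin{equation}\label{monomials}
t(\xi_1)\cdots t(\xi_m)\,t(\eta_n)^*\cdots t(\eta_1)^*,\qquad m+n\geq1.
\end{equation}
Its Fock representation is faithful \cite{pimsner}, \cite{fr}. Compression to the vacuum is a conditional expectation $\Phi:\TT(M)\to A$ that annihilates the monomials \eqref{monomials}. If $A$ is nuclear, so is $\TT(M)$ \cite[Theorem 7.2]{katsura}. If $M$ is countably generated and full, with faithful left action, then $A\to\TT(M)$ is a $KK$-equivalence \cite[Theorem 4.4]{pimsner}.

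\section{A universal coefficient theorem}\label{sec-uct}

In this section $X$ is any second countable sober space. For finite $X$, the bootstrap part of $E(X)$ is generated by copies of $\C$ placed at points, cf. \cite{mn1}. We recover such generators by embedding $X$ in a space with many points that have smallest neighbourhoods.

\begin{thm}\label{uct}
Let $A$ and $B$ be $C^*$-algebras over $X$. If every $A(U)$ lies in the bootstrap class, then the natural map
$$
E_*(X;A,B)\longrightarrow[K_A,K_B]_*
$$
is an isomorphism.
\end{thm}
\begin{proof}
Fix a base lattice $\Lambda$. Let $Y$ be the set of all filters in $\Lambda$, including $\Lambda$ itself, with the topology generated by the sets $[V]=\{y:V\in y\}$, $V\in\Lambda$. It is second countable and sober, and $[V]\cap[V']=[V\cap V']$. The principal filter $y_V$ generated by $V$ has $[V]$ as its smallest neighbourhood.

The map $j:X\to Y$, $j(x)=\{V\in \Lambda:x\in V\}$, satisfies $j^{-1}([V])=V$. We use it to view $A$ and $B$ as algebras over $Y$. Every open subset of $X$ is the preimage of an open subset of $Y$. So the distinguished ideals do not change, and (E1) gives $E_*(X;A,B)=E_*(Y;A,B)$. By (E2) there is an exact functor
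$$
L:E(Y)\to\DD(\Lambda),\qquad L(D)(V)=K(D([V])),
$$
preserving countable coproducts. In view of \eqref{restriction}, it suffices to show that $L$ is bijective on $E_*(Y;A,B)$.

For a $C^*$-algebra $D$, let $i_VD$ be $D$ with the constant structure map $y_V$. Equivariant homomorphisms $i_VD\to B'$ are the same as homomorphisms $D\to B'([V])$. Both functors in this adjunction preserve homotopies, stabilizations and extensions, so the adjunction descends to $E$-theory. Thus evaluation on the class of $1\in\C$ gives
\begin{equation}\label{cells}
E_*(Y;i_V\C,B')\cong K_*(B'([V]))
\end{equation}
for every $B'$ over $Y$. Since $L(i_V\C)=h_V$, comparison with \eqref{yoneda} shows that $L$ is bijective on $E_*(Y;i_V\C,B)$. By the five lemma, it is bijective on $E_*(Y;R,B)$ for all $R$ in the localizing class $\RR$ generated by the algebras $i_V\C$.

It remains to prove $A\in\RR$. By \eqref{cells}, Lemma \ref{cellular} applies to $H(D)=\bigoplus_{V\in\Lambda}K_*(D([V]))$. We get a morphism $R\to A$, with $R\in\RR$, whose cone $N$ satisfies $K_*(N([V]))=0$ for all $V$. The sets $[V]$ are closed under intersections. So Mayer--Vietoris sequences give $K_*(N(O))=0$ for their finite unions $O$, and continuity gives it for all open $O\subseteq Y$. Each $R(O)$ is in the bootstrap class, because evaluation at $O$ is exact and preserves sums. So is $A(O)$, by assumption. Hence $R(O)\to A(O)$ is an $E$-equivalence for every $O$, and $R\cong A$ by (E3).
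\end{proof}

\section{Open maps onto Dini spaces}\label{sec-open}

The purpose of this section is to extend an arbitrary continuous map from a compact metrizable space into a Dini space $X$ to an open map. We first construct one open surjection onto $X$, as a limit of finite graphs.

\subsection{Labelled graphs}
We denote the origin and the terminus of an edge $e$ by $o(e)$ and $r(e)$.

\begin{dfn}
A \emph{labelled graph} is a finite directed graph $G$ with an open set $W(e)\subseteq X$ for every edge $e$, such that
$$
W(e)\ll W(r(e)),\qquad\text{where }\ W(v):=\bigcup_{o(e)=v}W(e)\ \text{ for a vertex }v.
$$
\end{dfn}

We give the geometric realization $|G|$ the path metric $d$ with edges of length one; different components are at infinite distance. For $z\in|G|$, let $W(z)$ be the label of the vertex or open edge containing $z$. Then
\begin{equation}\label{usc}
W(z')\subseteq W(z)\qquad\text{for all $z'$ sufficiently close to }z.
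\end{equation}
Let $\tau\subseteq\Op(X)$ be a finite topology. The smallest member $\tau[x]$ of $\tau$ containing a point $x$ will be called a \emph{type}. Every member of $\tau$ is a union of types.

\begin{lem}\label{refine}
Let $G$ be a labelled graph whose labels lie in $\tau$, and let $Q$ be a compact subset of $U\in\tau$. There are a labelled graph $G'$ and a $\frac13$-Lipschitz map $\pi:|G'|\to|G|$ with the following properties. For every vertex $v$ of $G$ and every type $V\subseteq W(v)$, the graph $G'$ has a vertex $(v,V)$ with $\pi(v,V)=v$. Moreover:
\begin{itemize}
\item[i)] for every $z\in|G'|$ there is a type $V$ with $W(z)\ll V\subseteq W(\pi z)$;
\item[ii)] if $y\in|G|$ and $x\in W(y)$, then $x\in W(y')$ for a vertex $y'$ of $G'$ with $d(\pi y',y)\leq1$;
\item[iii)] if $d(z,(v,V))<3$, then $W(z)\subseteq V$;
\item[iv)] for every $x\in Q$ there is a type $V\subseteq U$ such that $x\in W(v,V)$ whenever $V\subseteq W(v)$.
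\end{itemize}
\end{lem}
\begin{proof}
Since $W(e)\ll W(r(e))$ and $Q$ is compact, we may choose open sets $C_V\ll V$, one for each type, so large that
\begin{equation}\label{cores}
W(e)\subseteq\bigcup_{V\subseteq W(r(e))}C_V\quad\text{for all edges }e,\qquad\quad Q\subseteq\bigcup_{V\subseteq U}C_V.
\end{equation}
Fix a pair $(v,V)$ with $V\subseteq W(v)$. Consider all triples $(e,V',V'')$, where $o(e)=v$ and $V',V''$ are types with $V'\subseteq V\cap W(e)$ and $V''\subseteq W(r(e))$. By \eqref{cores}, the sets $V'\cap C_{V''}$ cover $V$. So we may choose, for each triple, open sets
$$
L_1\ll L_2\ll L_3\ll V'\cap C_{V''}
$$
in such a way that the sets $L_1$ together cover $C_V$. For each triple we join $(v,V)$ to $(r(e),V'')$ by a new path of three edges, labelled $L_1,L_2,L_3$. We let $\pi$ map this path affinely onto $e$. This defines $G'$ and $\pi$. By construction,
\begin{equation}\label{hub}
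C_V\subseteq W(v,V)\ll V.
\end{equation}
In particular $L_3\ll W(r(e),V'')$, so $G'$ is a labelled graph.

Property i) holds with $V$ at the vertex $(v,V)$, and with $V'$ inside the path of a triple. For ii), choose an edge $e$ that contains $y$ or starts at $y$ and has $x\in W(e)$. Then \eqref{cores} and \eqref{hub} give a suitable vertex $y'=(r(e),V)$. Labels on paths leaving $(v,V)$ lie in $V$, and labels on paths entering it lie in $C_V$, which gives iii). Finally, iv) follows from \eqref{cores} and \eqref{hub}.
\end{proof}

\begin{prop}\label{open}
For every Dini space $X$ there is a continuous open surjection $f:Z\to X$ from a second countable locally compact Hausdorff space. If $X$ is compact, $Z$ may be taken compact.
\end{prop}
\begin{proof}
Adding to $X$ a point whose only neighbourhood is the whole space gives a compact Dini space in which $X$ is open. So we may assume that $X$ is compact and non-empty. Choose compact sets $Q_n$ and open sets $U_n\supseteq Q_n$ such that, whenever $U$ is a neighbourhood of $x$, we have $x\in Q_n\subseteq U_n\subseteq U$ for infinitely many $n$.

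Let $G_0$ be a single loop with label $X$. Let $\tau_n$ be the topology generated by $U_1,\dots,U_n$ and the labels of $G_{n-1}$. Let $G_n$ be obtained from $G_{n-1}$ by Lemma \ref{refine}, applied to $\tau_n$ and $Q_n\subseteq U_n$. Put $Z=\varprojlim|G_n|$. This is a compact metrizable space.

Let $z=(z_n)\in Z$. By i), the sets $W(z_n)$ are non-empty and $W(z_{n+1})\ll W(z_n)$. We claim that they generate a completely prime filter. Suppose that $W(z_k)$ is covered by a family of open sets. Then $W(z_{k+1})$ is covered by finitely many sets $U_m$, each contained in a member of the family. Take $n>k+1$ larger than all these $m$. By i), $W(z_n)\subseteq\tau_n[x]$ for some $x\in W(z_{k+1})$. One of the chosen $U_m$ contains $x$, hence also $\tau_n[x]$ and $W(z_n)$. This proves the claim. We define $f(z)$ to be the point with this neighbourhood filter. By \eqref{usc}, $f$ is continuous.

We now prove the following assertion:
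\begin{quote}
$(*)$ If $y\in|G_k|$ and $x\in W(y)$, there is $z\in Z$ with $f(z)=x$ and $d(z_k,y)\leq\frac32$.
\end{quote}
We construct points $y_n\in|G_n|$, $n\geq k$, with $y_k=y$ and $d(\pi y_{n+1},y_n)\leq1$. We do it in blocks, one for each member $U$ of a countable neighbourhood base at $x$. Suppose that $y_m$ is given and $x\in W(y_m)$. Choose $n>m$ with $x\in Q_n\subseteq U_n\subseteq U\cap W(y_m)$. Let $V=\tau_n[x']\subseteq U_n$ be the type provided for $x$ by iv). Since $x'\in W(y_m)$, property ii) gives $y_{m+1},\dots,y_{n-1}$ whose labels contain $x'$. Let $v$ be $y_{n-1}$ if this is a vertex, and the terminus of its edge otherwise. Then $x'\in W(v)$, so $V\subseteq W(v)$. We end the block with $y_n=(v,V)$. Its label contains $x$, so we can continue.

The maps $\pi$ contract distances by $\frac13$. Hence, for each $j$, the images of $y_n$ in $|G_j|$ converge to a point $z_j$, and $z=(z_j)$ belongs to $Z$. For $j\geq k$ we have $d(z_j,y_j)\leq\sum_{i\geq0}3^{-i}=\frac32$. If $n$ ends the block for $U$, then $W(z_n)\subseteq U$ by iii). So every neighbourhood of $x$ contains $f(z)$. Conversely, fix $j$, let $n$ be the end of a late block, and let $y'$ be the image of $y_n$ in $|G_j|$. By i) and \eqref{usc},
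$$
x\in W(y_n)\subseteq W(y')\subseteq W(z_j).
$$
So every neighbourhood of $f(z)$ contains $x$. Thus $f(z)=x$, which proves $(*)$.

Taking $k=0$ in $(*)$ shows that $f$ is onto. Let $O$ be a neighbourhood of $z\in Z$. For large $k$ it contains all $z'$ with $d(z'_k,z_k)\leq\frac32$. Then $(*)$ gives $f(z)\in W(z_k)\subseteq f(O)$. So $f$ is open.
\end{proof}

\subsection{Open extensions of continuous maps}

\begin{prop}\label{extend}
Let $\psi:P\to X$ be a continuous map from a compact metrizable space into a Dini space. There are a second countable locally compact Hausdorff space $P'\supseteq P$ and a continuous open map $\psi':P'\to X$ extending $\psi$.
\end{prop}
\begin{proof}
As before, we may assume that $X$ is compact and $P\neq\emptyset$. Take $f:Z\to X$ from Proposition \ref{open}, with $Z$ compact, and put
$$
\Gamma=\{(p,z)\in P\times Z:\psi(p)=f(z)\}.
$$
For an open set $V\subseteq X$, the condition $\psi(p)\in V\Leftrightarrow f(z)\in V$ defines the union of an open and a closed set. Letting $V$ run through a countable base, we see that $\Gamma$ is a $G_\delta$-set, hence completely metrizable. The projection $\Gamma\to P$ is open and onto, because $f$ is. A continuous open surjection from a completely metrizable space onto a compact metrizable space maps some compact subset onto the target \cite{michael2}. So there is a compact set $L\subseteq\Gamma$ that projects onto $P$.

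Give $P\times Z$ a sum metric $d$ of diameter at most one, and put
$$
P''=\{(p,z,s)\in P\times Z\times[0,1]:\ d((p,z),L)\leq s\}.
$$
If $(p,z,s)\in P''$ and $z'\in Z$, then $(p,z',\min\{1,s+d(z,z')\})\in P''$. Hence the projection $P''\to Z$ is open, and so is the map $(p,z,s)\mapsto f(z)$.

Let $P'$ be the image of $P''$ in $P\times\mathrm{Cone}(Z)$, where the cone is obtained by collapsing $Z\times\{0\}$. It is compact and metrizable, and its part at level $s=0$ is a copy of $P$. Since $L\subseteq\Gamma$, the map $(p,z,s)\mapsto f(z)$ descends to a continuous map $\psi':P'\to X$ extending $\psi$. It is open because its composition with the surjection $P''\to P'$ is open.
\end{proof}

\section{Cosheaves as $K$-theory of type I algebras}\label{sec-real}

Throughout this section $X$ is a Dini space, $\Lambda$ is a base lattice and $F$ is a cosheaf on $X$. We show that the homotopy classes of $F$ come from commutative algebras over $X$, and then assemble $F$ from these.

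\subsection{Labelled cubes}
A \emph{labelling} of the cube $I^n=[0,1]^n$ assigns an open set $W(\sigma)\subseteq X$ to each open face $\sigma$, so that $W(\sigma)\subseteq W(\rho)$ whenever $\rho\subseteq\overline\sigma$. We write $W(p)=W(\sigma)$ for $p\in\sigma$. Let $\Sigma$ be a locally closed union of open faces. The set $\Sigma(U)=\{p\in\Sigma:W(p)\subseteq U\}$ is open in $\Sigma$, and we put
$$
K_{\Sigma,W}(U)=K\big(C_0(\Sigma(U))\big),\qquad U\in\Op(X).
$$
This functor is usually not a cosheaf. For a single open face $\sigma$ it is a shift of $h_{W(\sigma)}$. If $\sigma$ has maximal dimension in $\Sigma$, there is a fibre sequence
\begin{equation}\label{faces}
K_{\sigma,W}\to K_{\Sigma,W}\to K_{\Sigma\setminus\sigma,W}.
\end{equation}
If $W'$ is a labelling with $W'(\sigma)\subseteq W(\sigma)$ for all $\sigma$, inclusions of ideals give a morphism $K_{\Sigma,W}\to K_{\Sigma,W'}$ compatible with \eqref{faces}.

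The next two lemmas correspond to the two cosheaf axioms. For open sets $V_0,V_1$ we define a labelling $W^+$ of $I^{n+1}$ as follows. If $W(p)\not\subseteq V_0\cup V_1$, then $W^+(p,s)=W(p)$ for all $s$. If $W(p)\subseteq V_0\cup V_1$, then
$$
W^+(p,s)=\begin{cases}W(p)\cap V_0,&s=0,\\ W(p)\cap V_0\cap V_1,&0<s<1,\\ W(p)\cap V_1,&s=1.\end{cases}
$$
This is a labelling, because the condition $W(p)\subseteq V_0\cup V_1$ passes to smaller labels. Composition with the projection $I^{n+1}\to I^n$ gives a morphism $K_{I^n,W}\to K_{I^{n+1},W^+}$.

\begin{lem}\label{split}
The induced map $[K_{I^{n+1},W^+},F]_*\to[K_{I^n,W},F]_*$ is bijective.
\end{lem}
\begin{proof}
By \eqref{faces} and the five lemma, it suffices to treat $K_{\sigma,W}\to K_{\sigma\times I,W^+}$ for one open face $\sigma$. After a shift we may assume that $\sigma$ is a point. Write $W$ for its label, and $W_0$, $W_{01}$, $W_1$ for the three labels on $I$. In both cases of the definition we have $W=W_0\cup W_1$ and $W_{01}=W_0\cap W_1$.

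Put $I_0=[0,\frac12]$ and $I_1=[\frac12,1]$, with $I_i(U)=I_i\cap I(U)$. Constant functions give a morphism between the squares
$$
\begin{array}{ccc}\C_W(U)&\to&\C_{W_0}(U)\\ \downarrow&&\downarrow\\ \C_{W_1}(U)&\to&\C_{W_{01}}(U)\end{array}
\qquad\text{and}\qquad
\begin{array}{ccc}C_0(I(U))&\to&C_0(I_0(U))\\ \downarrow&&\downarrow\\ C_0(I_1(U))&\to&\C_{W_{01}}(U),\end{array}
$$
naturally in $U$. The maps in the second square are restrictions, and evaluations at $\frac12$. Each $\C_{W_i}(U)\to C_0(I_i(U))$ is a homotopy equivalence, since functions vanishing at an endpoint of a closed interval form a contractible algebra.

Now apply $\map(K(-),F)$. By \eqref{yoneda}, the first square becomes the Mayer--Vietoris square of $F$ for $W_0$ and $W_1$, which is a pushout. The second square is a pullback along surjections, so it also becomes a pushout. The morphism of squares is an equivalence at three corners, hence at the fourth.
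\end{proof}

\begin{lem}\label{shrink}
Every morphism $K_{I^n,W}\to F$ factors through $K_{I^n,W'}$ for some labelling $W'$ such that $W'(\sigma)\ll W(\sigma)$ for all $\sigma$.
\end{lem}
\begin{proof}
Such labellings $W'$ form a directed set, since we may take unions. For a fixed face $\sigma$, every $V\ll W(\sigma)$ occurs as $W'(\sigma)$: label the faces in $\overline\sigma$ by $V$ and all others by $\emptyset$. Hence $\colim_{W'}F(W'(\sigma))=F(W(\sigma))$. By \eqref{yoneda}, the map
$$
\colim_{W'}\,[K_{\Sigma,W'},F]_*\longrightarrow[K_{\Sigma,W},F]_*
$$
is therefore bijective when $\Sigma$ is one open face. Directed colimits of abelian groups are exact. So \eqref{faces} and the five lemma show that it is bijective for all $\Sigma$, in particular for $\Sigma=I^n$.
\end{proof}

\begin{prop}\label{cycle}
Let $U\subseteq X$ be open and $\xi\in\pi_0F(U)$. There are a compact metrizable space $P$, a continuous map $\psi:P\to U$, and a morphism $K_{C(P)}\to F$ that sends $[1]\in K_0(C(P))=\pi_0K_{C(P)}(U)$ to $\xi$.
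\end{prop}
\begin{proof}
List the pairs $(V_0,V_1)\in\Lambda\times\Lambda$ in a sequence so that each occurs infinitely often. Label the point $I^0$ by $W_0=U$, and let $\eta_0:h_U\to F$ correspond to $\xi$. Given $\eta_{n-1}:K_{I^{n-1},W_{n-1}}\to F$, apply Lemma \ref{split} with the $n$-th pair, and then Lemma \ref{shrink}. We obtain a labelling $W_n$ of $I^n$ and a morphism $\eta_n:K_{I^n,W_n}\to F$ that extends $\eta_{n-1}$ up to homotopy.

We view each $W_n$ as a function on the Hilbert cube $I^\infty$. For $p\in I^\infty$ we have $W_n(p)\ll W_{n-1}(p)$. Moreover, if $(V_0,V_1)$ is the $n$-th pair, then
\begin{equation}\label{prime}
W_{n-1}(p)\subseteq V_0\cup V_1\ \Longrightarrow\ W_n(p)\subseteq V_0\ \text{ or }\ W_n(p)\subseteq V_1.
\end{equation}
For $V\in\Op(X)$ define the open set
$$
O(V)=\{p\in I^\infty:W_n(p)\subseteq V\text{ for some }n\},
$$
and let $P=I^\infty\setminus O(\emptyset)$.

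Let $p\in P$, and suppose that $W_n(p)$ is covered by a family of open sets. Then the non-empty set $W_{n+1}(p)$ is covered by finitely many members of $\Lambda$, each contained in a set of the family. Repeated use of \eqref{prime} shows that one of them contains some $W_m(p)$. So the sets $W_n(p)$ generate a completely prime filter, and this defines a point $\psi(p)\in U$. We have $\psi^{-1}(V)=P\cap O(V)$, so $\psi$ is continuous.

The inductive limit of the algebras $C_0(I^n(V))$ is $C_0(O(V))$. Thus the colimit of the functors $K_{I^n,W_n}$ is $K_\infty(V)=K(C_0(O(V)))$. By the Milnor exact sequence there is a morphism $\eta:K_\infty\to F$ extending all $\eta_n$. The extensions
$$
0\to C_0(O(\emptyset))\to C_0(O(V))\to C_0(\psi^{-1}(V))\to0
$$
show that the fibre of $K_\infty\to K_{C(P)}$ is a constant functor. Since $\emptyset$ is initial in $\Op(X)$ and $F(\emptyset)=0$, every morphism from a constant functor to $F$ is zero. Hence $\eta$ factors through $K_{C(P)}$. The resulting morphism extends $\eta_0$, so it sends $[1]$ to $\xi$.
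\end{proof}

\subsection{The realization theorem}
The algebras $C(P)$ just constructed are not open, and openness is what the crossed product construction will require. We repair this with the kernel $\TT_0$ of a character of the classical Toeplitz algebra. It is of type I, it contains a rank one projection $e\in \K$, and $K_*(D\otimes\TT_0)=0$ for every $D$ \cite{cuntz2}. Dadarlat \cite{dadarlat} uses $\OO_2$ for a similar purpose over Hausdorff spaces.

\begin{lem}\label{collar}
For every continuous map $\psi:P\to X$ from a compact metrizable space there is an open type I algebra $C$ over $X$ with $K_C\simeq K_{C(P)}$.
\end{lem}
\begin{proof}
Take $\psi':P'\to X$ from Proposition \ref{extend}, and put
$$
C=\{g\in C_0(P',\TT_0):g(P)\subseteq\C e\}.
$$
This is a type I $C_0(P')$-algebra. The map $\Prim C\to P'$ is open, because it sends $\{\mathfrak p:g\notin\mathfrak p\}$ onto $\{p:g(p)\neq0\}$. Composing it with $\psi'$ makes $C$ an open algebra over $X$. Restriction to $P$ maps $C(U)$ onto $C_0(\psi^{-1}(U))$. Its kernel is $C_0(\psi'^{-1}(U)\setminus P)\otimes\TT_0$, which has zero $K$-theory.
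\end{proof}

\begin{thm}\label{realization}
Every countable cosheaf on a Dini space $X$ is equivalent to $K_A$ for an open type I $C^*$-algebra $A$ over $X$.
\end{thm}
\begin{proof}
Let $\RR$ be the class of cosheaves for which the assertion holds. It is closed under countable sums, and under shifts by Bott periodicity. By Theorem \ref{uct}, a morphism between two members of $\RR$ comes from $E(X)$. By Lemma \ref{cones}, its cone is, up to a shift, the cosheaf of an extension of open type I algebras. So $\RR$ is localizing.

For a countable cosheaf $F$ put $H(F)=\bigoplus_{U\in\Lambda}\pi_*F(U)$. Apply Proposition \ref{cycle} to $F$ and its shifts, and then Lemma \ref{collar}. We see that each class in $\pi_nF(U)$ lies in the image of a morphism from a member of $\RR$. For $U\in\Lambda$ there are only countably many such classes. Taking the sum, we get a morphism from a member of $\RR$ to $F$ that is surjective on $H$. Lemma \ref{cellular}, used in the category of countable cosheaves, now gives a morphism $R\to F$ with $R\in\RR$ that is bijective on $H$. It is an equivalence on $\Lambda$, hence an equivalence.
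\end{proof}

Theorems \ref{uct} and \ref{realization} together give the following.

\begin{cor}
Let $X$ be a Dini space. The functor $A\mapsto K_A$ is an equivalence from the full subcategory of $E(X)$ formed by the algebras with all $A(U)$ in the bootstrap class onto the homotopy category of countable cosheaves on $X$.
\end{cor}

\section{Crossed products and classification}\label{sec-crossed}

An open algebra $A$ over a Dini space $X$ has in general many ideals besides the $A(U)$. In this section we find a completely positive map whose crossed product retains only the latter, and we deduce the main theorem. We fix $f:Z\to X$ as in Proposition \ref{open}, and a metric on $Z$.

\subsection{Equivariant completely positive maps}
We construct equivariant maps $A\to A$ by factoring through functions on $Z$. The use of Michael's selection theorem in this context is taken from \cite{hk}; see also \cite{gabe-o2}.

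\begin{lem}\label{povm}
Let $A$ be a $C^*$-algebra over $X$. Let $O\subseteq Z$ be a non-empty open set with compact closure, and let $b\in A(f(O))$ be positive. There is a positive map $T:C(\overline O)\to A$ with $T(1)=b$ such that $T(g)\in A(V)$ whenever $V\subseteq X$ is open and $g$ vanishes outside $f^{-1}(V)$.
\end{lem}
\begin{proof}
Choose non-empty open sets $O_w\subseteq O$, indexed by the vertices of a finitely branching rooted tree, as follows. The root corresponds to $O$, each set is the union of its children, and the sets at level $n\geq1$ have diameter at most $1/n$. Then $A(f(O_w))$ is the sum of the ideals $A(f(O_{w'}))$ over the children $w'$ of $w$. A positive element of a finite sum of ideals is a sum of positive elements of these ideals. So, starting with $b$ at the root, we find positive elements $b_w\in A(f(O_w))$ with $b_w=\sum_{w'}b_{w'}$.

Pick $z_w\in O_w$ and put $T_n(g)=\sum_{|w|=n}g(z_w)b_w$. Let $g$ be real, and let $\varepsilon_n$ bound its oscillation on sets of diameter at most $1/n$. For $m\geq n$ we have
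$$
-\varepsilon_nb\leq T_m(g)-T_n(g)\leq\varepsilon_nb.
$$
Hence $T_n$ converges pointwise to a positive map $T$ with $T(1)=b$. Suppose that $g$ has compact support in $\overline O\cap f^{-1}(V)$. For large $n$ and $|w|=n$, the condition $g(z_w)\neq0$ forces $f(O_w)\subseteq V$. So $T(g)\in A(V)$, and the general case follows by continuity.
\end{proof}

\begin{prop}\label{invariant}
Let $A$ be an open $C^*$-algebra over $X$. If an ideal $J$ in $A$ is preserved by every equivariant completely positive map $A\to A$, then $J=A(U)$ for some open set $U$.
\end{prop}
\begin{proof}
For a pure state $\omega$, let $\psi(\omega)\in X$ be the image under $\psi_A$ of the kernel of its GNS representation. The map $\psi$ is open, by \cite[3.4.11]{dixmier} and our assumption. For $z\in Z$, let $\Omega_z$ be the set of positive functionals of norm at most one that vanish on $A(X\setminus\overline{\{f(z)\}})$. It is a closed convex subset of the compact metrizable quasi-state space. Its extreme points are $0$ and the pure states $\omega$ with $\psi(\omega)\in\overline{\{f(z)\}}$.

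If $N$ is an open neighbourhood of such an $\omega$ in the pure state space, then the open set $\psi(N)$ contains $f(z)$. So it contains $f(z')$ for all $z'$ near $z$, and then $N$ meets $\Omega_{z'}$. By the Krein--Milman theorem, $z\mapsto\Omega_z$ is lower semicontinuous. Michael's selection theorem \cite{michael1} now shows that any point of any $\Omega_{z_0}$ lies on a continuous selection $z\mapsto\omega_z\in\Omega_z$.

Put $U=\psi_A(\Prim J)$. This set is open and $J\subseteq A(U)$. Let $x\in U$. Choose a pure state $\omega$ with $\psi(\omega)=x$ and a positive $a\in J$ with $\omega(a)>1$. Choose $z_0\in f^{-1}(x)$ and a continuous selection with $\omega_{z_0}=\omega$. Let $O$ be a relatively compact open neighbourhood of $z_0$ such that $\omega_z(a)\geq1$ on $\overline O$.

For a positive $b\in A(f(O))$, take $T$ from Lemma \ref{povm} and put
$$
\theta(c)=T\big(z\mapsto\omega_z(c)\big),\qquad c\in A.
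$$
The map $\theta$ is completely positive, since it factors positively through a commutative algebra. It is equivariant, since $\omega_z$ vanishes on $A(V)$ when $f(z)\notin V$. Hence $b\leq\theta(a)\in J$, and so $b\in J$. Thus $A(f(O))\subseteq J$ for an open neighbourhood $f(O)$ of $x$. As $x\in U$ was arbitrary, $A(U)\subseteq J$.
\end{proof}

\subsection{Crossed products with prescribed ideals}
For commutative coefficients, a construction of the following kind is the main result of \cite{hk}, where strong pure infiniteness is also announced.

\begin{thm}\label{crossed}
Let $A$ be a stable type I $C^*$-algebra over a Dini space $X$ such that $\psi_A$ is open and surjective. There is a completely positive map $\varrho:A\to A$ such that $B=C^*(A,\varrho)$ belongs to $\CC$, $\Prim B\cong X$, and the inclusion $A\subseteq B$ induces an equivalence $K_A\simeq K_B$.
\end{thm}
\begin{proof}
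Choose a sequence $(\varrho_k)_{k\geq1}$ that is point-norm dense in the equivariant completely positive contractions on $A$, and such that the set $N=\{k:\varrho_k=\mathrm{id}\}$ is infinite. Since $A$ is stable, its multiplier algebra contains isometries $v_k$ with orthogonal ranges. Put
$$
\varrho(a)=\sum_{k\geq1}2^{-k}\varrho_k(v_k^*av_k).
$$
The map $a\otimes b\mapsto(2^{-k/2}av_k\otimes b)_k$ preserves inner products. It sends $av_k^*\otimes b$ to a non-zero multiple of $a\otimes b$ in the $k$-th summand. So it identifies $M:=M_\varrho$ with $\bigoplus_kM_{\varrho_k}$. For $k\in N$ the summand is the trivial correspondence $A$. Hence no non-zero element of $A$ acts compactly, and $B=\TT(M)$. In particular, $B$ is nuclear. It is stable because it contains $A$ non-degenerately.

For $k\in N$, the $k$-th summand defines an isometry $s_k$ in the multiplier algebra of $B$, which commutes with $A$. These isometries have orthogonal ranges, and $s_k^*t(\xi)\in A$ is the $k$-th component of $\xi\in M$. This component tends to zero. Checking on $A$ and on the monomials \eqref{monomials}, we get
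\begin{equation}\label{inner}
\|s_k^*xs_l-\delta_{k,l}\Phi(x)\|\longrightarrow0\quad\text{as }k,l\to\infty\text{ in }N,\qquad x\in B.
\end{equation}

\emph{Ideals.} Let $B(U)$ be the ideal generated by $A(U)$. Since $\varrho$ is equivariant, $A(U)M\subseteq MA(U)$. So $M_U:=M/MA(U)$ is a correspondence over $A/A(U)$, and the universal properties give $B/B(U)\cong\TT(M_U)$. Therefore $B(U)\cap A=A(U)$. As the Fock representation of $\TT(M_U)$ is faithful, for positive $a\in B$ we have
\begin{equation}\label{detect}
a\in B(U)\iff\Phi(w^*aw)\in A(U)\ \text{ for all }w\in B.
\end{equation}

Let $J$ be an ideal in $B$ and $a\in J\cap A$. For $\xi=c\otimes d\in M_{\varrho_k}$ we have $d^*\varrho_k(c^*ac)d=t(\xi)^*a\,t(\xi)\in J$. Letting $c$ and $d$ run through an approximate unit gives $\varrho_k(a)\in J\cap A$. By density and Proposition \ref{invariant}, $J\cap A=A(U)$ for some $U$, so $B(U)\subseteq J$. On the other hand, \eqref{inner} shows that $\Phi(J)\subseteq J\cap A$. Hence $J\subseteq B(U)$ by \eqref{detect}.

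Since $\psi_A$ is onto, $A(U)$ determines $U$. So $U\mapsto B(U)$ is an order isomorphism from $\Op(X)$ onto the ideal lattice of $B$. By sobriety it comes from a homeomorphism $\Prim B\cong X$.

\emph{$K$-theory.} Both $M$ and $M_U$ contain the trivial correspondence as a summand, so they are full and have faithful left actions. Thus $A\to B$ and $A/A(U)\to B/B(U)$ are $KK$-equivalences. By the five lemma, $K_A\to K_B$ is an equivalence. The nuclear algebras $B$ and $B/B(U)$ are $KK$-equivalent to type I algebras, so $B(U)$ satisfies the UCT.

\emph{Absorption of $\OO_\infty$.} By \cite[Definition 5.1 and Theorem 8.6]{kr}, it suffices to prove the following. For positive $a_1,a_2\in B$, $x\in B$ and $\varepsilon>0$, there are $d_1,d_2\in B$ with
\begin{equation}\label{spi}
\|d_i^*a_id_i-a_i\|<\varepsilon\quad(i=1,2),\qquad\|d_2^*xd_1\|<\varepsilon.
\end{equation}
The positive elements $\Phi(w^*a_iw)$, $w\in B$, generate an ideal of $B$. It is of the form $B(U)$, so it contains $a_i$ by \eqref{detect}. Hence there are finitely many $w_{ij},y_{ij}\in B$ with
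$$
\Big\|a_i-\sum_jy_{ij}^*\,\Phi(w_{ij}^*a_iw_{ij})\,y_{ij}\Big\|<\frac\varepsilon2.
$$
Put $d_i=\sum_jw_{ij}s_{k_{ij}}y_{ij}$, where the indices $k_{ij}\in N$ are pairwise distinct. If they are large enough, \eqref{inner} gives \eqref{spi}.
\end{proof}

\subsection{The classification theorem}
We call two pairs $(X,F)$ and $(X',F')$ \emph{equivalent} if there are a homeomorphism $h:X\to X'$ and an equivalence between the cosheaves $F$ and $U\mapsto F'(h(U))$.

\begin{thm}\label{main}
Let $X$ be a Dini space.
\begin{itemize}
\item[i)] For every countable cosheaf $F$ on $X$ there are a type I $C^*$-algebra $A$ and a completely positive map $\varrho:A\to A$ such that $B=C^*(A,\varrho)$ belongs to $\CC$, $\Prim B\cong X$ and $K_B\simeq F$.
\item[ii)] Let $B_1,B_2\in\CC$, with primitive ideal spaces identified with $X$. Every equivalence $K_{B_1}\to K_{B_2}$ is homotopic to one induced by an equivariant isomorphism $B_1\to B_2$.
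\end{itemize}
Consequently, $B\mapsto(\Prim B,K_B)$ is a bijection from the isomorphism classes in $\CC$ onto the equivalence classes of pairs consisting of a Dini space and a countable cosheaf on it. Every algebra in $\CC$ is a crossed product of a type I algebra by a completely positive map.
\end{thm}
\begin{proof}
i). Theorem \ref{realization} gives an open type I algebra $A_0$ over $X$ with $K_{A_0}\simeq F$. Put
$$
A=\big(A_0\oplus C_0(Z\times(0,1])\big)\otimes\K,
$$
where the second summand lies over $X$ through $f$. Then $\psi_A$ is open and surjective. The new summand is contractible over each open set, so $K_A\simeq F$. Now apply Theorem \ref{crossed}.

ii). By Theorem \ref{uct}, the equivalence and its inverse lift to mutually inverse morphisms in $E(X)$. Theorem \ref{kg} then provides the isomorphism.

The bijection follows from i) and ii). For the last statement, apply i) to the invariant of a given algebra in $\CC$, and then use ii).
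\end{proof}

\begin{cor}
Unital, separable, nuclear, $\OO_\infty$-stable $C^*$-algebras whose ideals satisfy the UCT are classified by the triples $(\Prim B,K_B,[1_B])$. The triples that occur are exactly the $(X,F,u)$ with $X$ a compact Dini space, $F$ a countable cosheaf on $X$, and $u\in\pi_0F(X)$.
\end{cor}
\begin{proof}
An algebra $B\in\CC$ with $\Prim B$ compact contains a full projection \cite{pr}, and its projections are properly infinite. By \cite{cuntz1}, each class in $K_0(B)$ is then represented by a full projection $p$, unique up to Murray--von Neumann equivalence. The corner $pBp$ has the invariant $(\Prim B,K_B,[p])$. Every unital algebra $D$ as in the statement is such a corner in $D\otimes\K\in\CC$. So the assertion follows from Theorem \ref{main}.
\end{proof}

\begin{rem}\label{rational}
By Theorem \ref{main}, an algebra $B\in\CC$ absorbs the universal UHF algebra if and only if all groups $K_*(B(U))$ are rational vector spaces. The Chern character identifies rational $KU$-modules with $\Z/2$-graded complexes of $\Q$-vector spaces. So these algebras are classified by algebraic data: a Dini space $X$, and a functor from $\Op(X)$ to such complexes, up to quasi-isomorphism, which has countable homology and satisfies the cosheaf axioms up to quasi-isomorphism. All such data occur.
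\end{rem}

\begin{ex}
Let $g:T\to X$ be any continuous map from a separable metric absolute neighbourhood retract into a Dini space. Then $F(U)=KU\wedge g^{-1}(U)_+$ is a countable cosheaf. Theorem \ref{main} yields a unique $B\in\CC$ with invariant $(X,F)$, and $K_*(B(U))$ is the $K$-homology of the space $g^{-1}(U)$.

Take $g$ to be the identity on the Hilbert cube. The complement of every point is contractible, so every simple quotient of $B$ has zero $K$-theory and is isomorphic to $\OO_2\otimes\K$. Nevertheless $K_0(B)=\Z$. In this way the phenomenon discovered in \cite{dadarlat} is accounted for by a non-zero cosheaf that vanishes at every point.
\end{ex}

\begin{thebibliography}{99}

\bibitem{bm} \textsc{R. Bentmann} and \textsc{R. Meyer}. A more general method to classify up to equivariant $KK$-equivalence. \emph{Doc. Math.} \textbf{22} (2017), 423--454.

\bibitem{bunke1} \textsc{U. Bunke}. $KK$- and $E$-theory via homotopy theory. \emph{Orbita Math.} \textbf{1} (2024), 103--210.

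\bibitem{bunke2} \textsc{U. Bunke}. $E$-theory of $X$-$C^*$-algebras and functor formalisms. Preprint.

\bibitem{cuntz1} \textsc{J. Cuntz}. $K$-theory for certain $C^*$-algebras. \emph{Ann. of Math.} \textbf{113} (1981), 181--197.

\bibitem{cuntz2} \textsc{J. Cuntz}. $K$-theory and $C^*$-algebras. Lecture Notes in Math., vol. 1046 (Springer, 1984), 55--79.

\bibitem{dadarlat} \textsc{M. Dadarlat}. Fiberwise $KK$-equivalence of continuous fields of $C^*$-algebras. \emph{J. K-Theory} \textbf{3} (2009), 205--219.

\bibitem{de} \textsc{M. Dadarlat} and \textsc{G. A. Elliott}. One-parameter continuous fields of Kirchberg algebras. \emph{Comm. Math. Phys.} \textbf{274} (2007), 795--819.

\bibitem{dm} \textsc{M. Dadarlat} and \textsc{R. Meyer}. $E$-theory for $C^*$-algebras over topological spaces. \emph{J. Funct. Anal.} \textbf{263} (2012), 216--247.

\bibitem{dixmier} \textsc{J. Dixmier}. \emph{$C^*$-algebras} (North-Holland, 1977).

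\bibitem{exel} \textsc{R. Exel}. A new look at the crossed-product of a $C^*$-algebra by an endomorphism. \emph{Ergodic Theory Dynam. Systems} \textbf{23} (2003), 1733--1750.

\bibitem{fr} \textsc{N. J. Fowler} and \textsc{I. Raeburn}. The Toeplitz algebra of a Hilbert bimodule. \emph{Indiana Univ. Math. J.} \textbf{48} (1999), 155--181.

\bibitem{gabe-o2} \textsc{J. Gabe}. A new proof of Kirchberg's $\OO_2$-stable classification. \emph{J. Reine Angew. Math.} \textbf{761} (2020), 247--289.

\bibitem{gabe-lift} \textsc{J. Gabe}. Lifting theorems for completely positive maps. \emph{J. Noncommut. Geom.} \textbf{16} (2022), 391--421.

\bibitem{gabe-class} \textsc{J. Gabe}. Classification of $\OO_\infty$-stable $C^*$-algebras. \emph{Mem. Amer. Math. Soc.} \textbf{293} (2024), no. 1461.

\bibitem{hk} \textsc{H. Harnisch} and \textsc{E. Kirchberg}. The inverse problem for primitive ideal spaces. Preprint (2005), arXiv:2401.05917.

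\bibitem{katsura} \textsc{T. Katsura}. On $C^*$-algebras associated with $C^*$-correspondences. \emph{J. Funct. Anal.} \textbf{217} (2004), 366--401.

\bibitem{katsura4} \textsc{T. Katsura}. A class of $C^*$-algebras generalizing both graph algebras and homeomorphism $C^*$-algebras IV, pure infiniteness. \emph{J. Funct. Anal.} \textbf{254} (2008), 1161--1187.

\bibitem{kirchberg} \textsc{E. Kirchberg}. Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren. In \emph{$C^*$-algebras (M\"unster, 1999)} (Springer, 2000), 92--141.

\bibitem{kirchberg2} \textsc{E. Kirchberg}. Extensions of amenable $C^*$-algebras with given spectrum. Lecture abstract (2011).

\bibitem{kr} \textsc{E. Kirchberg} and \textsc{M. R\o rdam}. Infinite non-simple $C^*$-algebras: absorbing the Cuntz algebra $\OO_\infty$. \emph{Adv. Math.} \textbf{167} (2002), 195--264.

\bibitem{kumjian} \textsc{A. Kumjian}. On certain Cuntz--Pimsner algebras. \emph{Pacific J. Math.} \textbf{217} (2004), 275--289.

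\bibitem{kwa} \textsc{B. K. Kwa\'sniewski}. Exel's crossed product and crossed products by completely positive maps. \emph{Houston J. Math.} \textbf{43} (2017), 509--567.

\bibitem{ln} \textsc{M. Land} and \textsc{T. Nikolaus}. On the relation between $K$- and $L$-theory of $C^*$-algebras. \emph{Math. Ann.} \textbf{371} (2018), 517--563.

\bibitem{mn1} \textsc{R. Meyer} and \textsc{R. Nest}. $C^*$-algebras over topological spaces: the bootstrap class. \emph{M\"unster J. Math.} \textbf{2} (2009), 215--252.

\bibitem{mn2} \textsc{R. Meyer} and \textsc{R. Nest}. $C^*$-algebras over topological spaces: filtrated $K$-theory. \emph{Canad. J. Math.} \textbf{64} (2012), 368--408.

\bibitem{michael1} \textsc{E. Michael}. Continuous selections I. \emph{Ann. of Math.} \textbf{63} (1956), 361--382.

\bibitem{michael2} \textsc{E. Michael}. A theorem on semi-continuous set-valued functions. \emph{Duke Math. J.} \textbf{26} (1959), 647--651.

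\bibitem{neeman} \textsc{A. Neeman}. The Grothendieck duality theorem via Bousfield's techniques and Brown representability. \emph{J. Amer. Math. Soc.} \textbf{9} (1996), 205--236.

\bibitem{pr} \textsc{C. Pasnicu} and \textsc{M. R\o rdam}. Purely infinite $C^*$-algebras of real rank zero. \emph{J. Reine Angew. Math.} \textbf{613} (2007), 51--73.

\bibitem{phillips} \textsc{N. C. Phillips}. A classification theorem for nuclear purely infinite simple $C^*$-algebras. \emph{Doc. Math.} \textbf{5} (2000), 49--114.

\bibitem{pimsner} \textsc{M. V. Pimsner}. A class of $C^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\Z$. \emph{Fields Inst. Commun.} \textbf{12} (1997), 189--212.

\bibitem{rordam1} \textsc{M. R\o rdam}. Classification of certain infinite simple $C^*$-algebras. \emph{J. Funct. Anal.} \textbf{131} (1995), 415--458.

\bibitem{rordam2} \textsc{M. R\o rdam}. Classification of extensions of certain $C^*$-algebras by their six term exact sequences in $K$-theory. \emph{Math. Ann.} \textbf{308} (1997), 93--117.

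\bibitem{stw} \textsc{C. Schafhauser}, \textsc{A. Tikuisis} and \textsc{S. White}. Nuclear $C^*$-algebras: 99 problems. arXiv:2506.10902.

\end{thebibliography}
\end{document}
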